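\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newenvironment{dfn}{\medskip\refstepcounter{thm}\noindent{\bf Definition \thethm\ }}{\medskip}
\newenvironment{proof}{\medskip\noindent{\it Proof.\ }}{\hfill$\square$\medskip}
\def\eq#1{{\rm(\ref{#1})}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\d{{\rm d}}\def\pd{\partial}
\def\Si{\Sigma}\def\om{\omega}\def\de{\delta}\def\ep{\epsilon}
\def\ka{\kappa}\def\la{\lambda}\def\vp{\varphi}\def\w{\wedge}
\def\Sp{\mathcal S}\def\ra{\rightarrow}\def\iy{\infty}
\def\spt{\mathop{\rm spt}}\def\id{{\rm id}}\def\ha{{\textstyle\frac12}}
\begin{document}
\title{Uniqueness of tangent cones for\\ special Lagrangian 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The subject of this paper is the local structure of singular special Lagrangian 3-folds (SL 3-folds). Joyce \cite{Joyc} proposed to study their singularities using integrable systems, and predicted that SL cones in $\C^3$ are plentiful and come in continuous families. This has since been confirmed \cite{CaMc,HaKa,HPO}. But a cone is a model for a singular point only if the 3-fold converges to it under magnification, and compactness gives this only along a subsequence. As the scale shrinks, the 3-fold might keep rotating, or wander through one of these families. Our main result, Theorem \ref{main}, is that it never does.
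\begin{quote}
{\it Every special Lagrangian integral current in $\C^3$, or in a Calabi--Yau $3$-fold, has a unique tangent cone at every interior point. So does every associative integral current in a $7$-manifold with a $G_2$-structure.}
\end{quote}
Nothing is assumed about the cone. It may have any multiplicities and any singular rays, and need not be Jacobi integrable. We also prove uniqueness of tangent cones at infinity, and show in Corollary \ref{discrete} that {\it below any bound, SL cones in $\C^3$ have only finitely many different densities}.

Uniqueness of tangent cones is known for 2-dimensional area-minimizing and semicalibrated currents \cite{Whit,PuRi}, and for complex and almost complex cycles \cite{Bell}. For area-minimizing $m$-currents it holds at $\mathcal H^{m-2}$-almost every point \cite{DMS,KrWi}. At a given point it holds if some tangent cone has multiplicity one and a smooth embedded link, by Allard and Almgren \cite{AlAl} and Simon \cite{Sim1}. It also holds for certain multiplicity one cylinders, see Simon \cite{Sim2}, Sz\'ekelyhidi \cite{Szek}, and Collins and Li \cite{CoLi}. The closest result to ours is due to Li \cite{Li}. He treats multiplicity one SL cones in $\C^3$ whose links are immersed with transverse double points, assuming Jacobi integrability and a condition on the graph of intersections.

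Section \ref{s2} gives the background. The slices of an associative 3-fold by small spheres are nearly pseudoholomorphic 2-cycles in $\Sp^6$. Following Simon \cite{Sim1}, we look for a {\it \L ojasiewicz inequality} for such cycles. There are two difficulties. Near a multiple curve the cycles can have arbitrarily large genus, and even when the genus is bounded they can develop nodes.

We deal with the first in \S\ref{s3} and \S\ref{s4}. In \S\ref{s3} we show that nearby points of a nearly pseudoholomorphic cycle have nearby tangent planes, on average. In \S\ref{s4} we use this to collapse clusters of sheets and reglue them, and so replace the cycle by a surface of {\it bounded genus}. This is the main new step.

For the second we use integrable systems. Section \ref{s5} solves the harmonic map equation on a long neck with loop groups, and shows that the answer is {\it analytic} in $1/\log|t|$ and $t\log|t|$, where $t$ is the gluing parameter. In \S\ref{s6} this reduces the problem to a function of finitely many variables definable in an o-minimal structure, and yields the inequality. Section \ref{s7} deduces the uniqueness theorem, and closes with an open problem.

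\section{Calibrated 3-folds and their links}
\label{s2}

We take calibrations from Harvey and Lawson \cite{HaLa}, and the standard facts on currents and varifolds from Simon \cite{Sim3}.

\begin{dfn} Let $\om_0$ and $\Omega$ be the K\"ahler form and holomorphic volume form of $\C^3$, and put $\vp={\rm Re}\,\Omega+\d x_7\w\om_0$ on $\R^7=\C^3\oplus\R$. A $G_2$-{\it structure} on a 7-manifold is a smooth 3-form which is linearly equivalent to $\vp$ at each point. It determines a metric. An {\it associative current}\/ is a locally integral 3-current $N$ without boundary, on whose unit tangent 3-vector this form equals 1 almost everywhere. An {\it SL current}\/ in a 6-manifold $X$ with an ${\rm SU}(3)$-structure is defined in the same way using ${\rm Re}\,\Omega$. A {\it tangent cone} to $N$ at a point is a limit of $r_i^{-1}N$ with $r_i\ra0$, in coordinates centred there. The {\it density} of a cone is its mass in the unit ball divided by $4\pi/3$.
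\end{dfn}

If $N$ is SL in $X$ then $N\times\{0\}$ is associative in $X\times\R$. So we need only consider associative currents.

\subsection{Cycles and maps in $\Sp^6$}

Define the cross product by $(a\times b)\cdot c=\vp(a,b,c)$. The unit sphere $\Sp^6$ has an almost complex structure $J_xv=x\times v$, with Hermitian form $\om=\iota_x\vp$. The form $\d\om=3\vp|_{\Sp^6}$ has comass at most 3, and $\d\om(v,Jv,\cdot)=0$. For an integral 2-cycle $\Si$ in $\Sp^6$ of mass ${\bf M}(\Si)$, define
\[
F(\Si)=\textstyle\int_\Si\om\quad\text{and}\quad D(\Si)={\bf M}(\Si)-F(\Si)\ge0.
\]
The link of an associative cone of density $\Theta$ has $D=0$ and $F=4\pi\Theta$.

For a Lipschitz map $u:S\ra\Sp^6$ from a Riemann surface, write $E(u)=\ha\int|\d u|^2$. In conformal coordinates $(x,y)$, put
\[
F(u)=\textstyle\int\vp(u,u_x,u_y)\quad\text{and}\quad
D(u)=E(u)-F(u)=\ha\int|u_y-u\times u_x|^2.
\]
The formulae for $E$ and $F$ also make sense for $w:S\ra\R^7$. If $S$ is closed, the isoperimetric inequality for cycles in $\R^7$ gives, with an absolute constant,
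\begin{equation}
|F(w)|\le CE(w)^{3/2}.\label{iso}
\end{equation}

\subsection{A gradient inequality}

For small $h>0$ put $\ell_1(h)=\log(1/h)$ and $\ell_{n+1}=\log\ell_n$, and define
\[
\ka_n(h)=h\,\ell_1(h)\cdots\ell_{n-1}(h)\,\ell_n(h)^2,\qquad\ka_n(0)=0.
\]
Near 0 the $\ka_n$ are increasing and subadditive, with $\ka_n=o(h^{1/2})$ and $\ka_{n+1}=o(\ka_n)$. Also $1/\ka_n=(1/\ell_n)'$ is {\it integrable} at 0. Write $\R_{\rm an,exp}$ for the o-minimal structure generated by $\exp$ and by the restrictions of analytic functions to compact boxes.

\begin{prop} Let\/ $U\subset\R^k$ be bounded, open and connected, and $f:U\ra\R$ be smooth, with\/ $U$ and\/ $\nabla f$ definable in $\R_{\rm an,exp}$. For each\/ $c\in\R$ there exist\/ $n$ and $\ep>0$ such that\/ $|\nabla f|\ge\ka_n(|f-c|)$ wherever $|f-c|<\ep$.
\label{KL}
\end{prop}

\begin{proof} By Speissegger \cite{Spei}, the Pfaffian closure $\mathcal P$ of $\R_{\rm an}$ is o-minimal, defines $\exp$, and defines every Rolle leaf of a definable nonsingular $C^1$ 1-form. The graph of $f$ is a Rolle leaf of $\d z-\d f$ on $U\times\R$, so $f$ is definable in $\mathcal P$.

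Apply Kurdyka's theorem \cite[Th.~1]{Kurd} to $|f-c|$ on the set where it is positive. This gives a definable increasing $C^1$ function $\Psi$, with $\Psi(0+)=0$, such that $\Psi'(|f-c|)\,|\nabla f|\ge1$ when $|f-c|$ is small and positive. By Lion, Miller and Speissegger \cite{LMS}, every function of one variable definable in $\mathcal P$ is bounded near $\iy$ by an iterate of $\exp$. Applied to $1/\Psi^{-1}(1/y)$, this gives $\Psi\le1/\ell_n$ near 0 for some $n$. Now $1/\ell_n-\Psi$ is definable, nonnegative and tends to 0, so it is nondecreasing near 0. Hence $\Psi'\le1/\ka_n$.
\end{proof}

\section{The tangent planes of a nearly holomorphic cycle}
\label{s3}

In \S\ref{s3} and \S\ref{s4} we fix $A>0$, and $C$ denotes constants depending only on $A$. Fix a smooth $\chi:[0,\iy)\ra[0,1]$ equal to 1 on $[0,1]$ and to 0 on $[2,\iy)$. First we improve a given cycle by a standard penalization argument.

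\begin{lem} Let\/ $\Si_0$ be an integral\/ $2$-cycle in $\Sp^6$ with\/ ${\bf M}(\Si_0)\le A$ and\/ $D(\Si_0)\le\de^2\le1$. Then there is another, $\Si$, with\/ $D(\Si)\le\de^2$ and\/ $|F(\Si)-F(\Si_0)|\le3\de^2$, whose generalized mean curvature in $\R^7$ is at most\/ $6$. Its mass measure $\mu$ satisfies $\mu(B_r(x))\le Cr^2$ for all\/ $x,r$, and $\mu(B_r(x))\ge r^2/C$ for $x\in\spt\Si$ and\/ $r\le1$.
\label{select}
\end{lem}

\begin{proof} Minimize $D(\Si_0+\pd W)+{\bf M}(W)$ over integral 3-currents $W$ in $\Sp^6$. As $|F(\pd W)|\le3{\bf M}(W)$, the masses of $W$ and $\pd W$ are bounded along a minimizing sequence, so a minimizer exists. Put $\Si=\Si_0+\pd W$. Comparison with $W=0$ gives the first two claims. Also ${\bf M}(\Si)\le{\bf M}(\Si+\pd W')+4{\bf M}(W')$ for all $W'$, so $\Si$ has mean curvature at most 4 in $\Sp^6$. The rest follows from the monotonicity formula.
\end{proof}

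Write $T_x\in\Lambda^2\R^7$ for the unit tangent 2-vector of $\Si$, and define $\gamma_x\ge0$ by $\gamma_x^2=1-\om(T_x)$. Then $\int\gamma^2\d\mu\le\de^2$. The next result uses the displacement $y-x$ on $\Si\times\Si$. Zhang \cite{Zhan} has used this displacement, and the self-intersection of the diagonal, to bound the genus and total curvature of a simple pseudoholomorphic curve by its area. We need a version for cycles which are only nearly holomorphic.

\begin{prop} In the situation above, for $\de\le\rho\le\ha$ we have
\[
\iint_{|x-y|\le\rho}|T_x-T_y|^2\,\d\mu(x)\,\d\mu(y)\le C\rho^4.
\]
\label{tilt}
\end{prop}

\begin{proof} Give $\Sp^6\times\Sp^6$ the product almost complex structure $J$, and let $\om_1,\om_2$ be the pull-backs of $\om$. Fix a unitary connection $\nabla$ on $T\Sp^6$. Regard $V(x,y)=y-(x\cdot y)x$ as a section of the pull-back of $T\Sp^6$ from the first factor. On the diagonal $\nabla_\xi V=\xi_2-\xi_1$ for $\xi=(\xi_1,\xi_2)$. So for $|x-y|\le1$ we have
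\begin{equation}
\nabla_\xi V=\mathcal T\xi_2-\xi_1+O(|V||\xi|),\qquad
\nabla_{J\xi}V=J\nabla_\xi V+O(|V||\xi|),\label{dV}
\end{equation}
where $\mathcal T$ is parallel transport from $y$ to $x$. Put $s^2=|V|^2+\rho^2$ when $|x-y|\le1$, and $s=1$ elsewhere. Define smooth forms
\[
\alpha=\chi(2|x-y|)\,s^{-2}\om_x(V,\nabla V),\qquad
\beta=\d\alpha+K(\om_1+\om_2).
\]
Where $|x-y|\ge\ha$ the form $\d\alpha$ is bounded. Elsewhere $\d\alpha=\Xi(\nabla V,\nabla V)+O(1)$, the error coming from the curvature of $\nabla$. Here $\Xi$ is the $(1,1)$-form on $T_x\Sp^6$ with
\[
\Xi(a,Ja)=2s^{-2}|a|^2-2s^{-4}\bigl((V\cdot a)^2+(JV\cdot a)^2\bigr).
\]
This lies between $2\rho^2s^{-4}|a|^2$ and $2s^{-2}|a|^2$. In particular the errors in \eq{dV} have $\Xi$-norm $O(|\xi|)$. So by the Cauchy--Schwarz inequality for $\Xi$, for a large absolute constant $K$ we have
\begin{equation}
\beta(\xi,J\xi)\ge|\xi|^2+C^{-1}\rho^{-2}|\mathcal T\xi_2-\xi_1|^2\,{\bf 1}_{|x-y|\le\rho}.\label{tame}
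\end{equation}
Also $|\beta|\le Cs^{-2}$, and by \eq{dV} the $J$-anti-invariant part $\beta^-$ of $\beta$ is $O(s^{-1})$.

On a complex 2-plane, $\beta\w\beta$ is the sum of $\beta^-\w\beta^-\ge0$ and twice the determinant of the Hermitian form $\beta(\xi,J\xi)$. So for complex lines $l_x,l_y$ at $x,y$, written as unit 2-vectors, \eq{tame} gives
\[
(\beta\w\beta)(l_x\w l_y)\ge C^{-1}\rho^{-4}|l_x-\mathcal Tl_y|^2\,{\bf 1}_{|x-y|\le\rho}.
\]

Now write $T_x=X\w(\cos\theta\,JX+\sin\theta\,Z)$ with $X,JX,Z$ orthonormal, so that $|\theta|\le C\gamma_x$. Let $l_x$ be the complex line through $X-\ha\sin\theta\,JZ$. Then $T_x=l_x+T_x^-+O(\gamma_x^2)$, where $T_x^-=\ha\sin\theta\,(X\w Z-JX\w JZ)$ is anti-invariant. The 4-vectors $T_x^-\w l_y$ and $l_x\w T_y^-$ pair only with the anti-invariant part of $\beta\w\beta$, which is $O(s^{-3})$. Therefore
\begin{align*}
(\beta\w\beta)(T_x\w T_y)\ge{}&\bigl(C^{-1}\rho^{-4}|T_x-T_y|^2-C\rho^{-2}\bigr){\bf 1}_{|x-y|\le\rho}\\
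&-C(\gamma_x+\gamma_y)s^{-3}-C(\gamma_x^2+\gamma_y^2)s^{-4}.
\end{align*}
Integrate this over $\Si\times\Si$. By Lemma \ref{select} we have $\int s^{-3}\d\mu(y)\le C/\rho$ and $\int s^{-4}\d\mu(y)\le C/\rho^2$. So the negative terms contribute at most $C(1+\de/\rho+\de^2/\rho^2)\le C$. On the left, $\Si\times\Si$ is a cycle on which $\alpha\w\d\om_j$ and $\om_j\w\om_j$ vanish. Stokes' Theorem gives $\int\beta\w\beta=2K^2F(\Si)^2\le C$, and the result follows.
\end{proof}

\section{Reduction to surfaces of bounded genus}
\label{s4}

The aim of this section is to prove the following.

\begin{thm} For each $A>0$ there exists $C$ with the following property. Let\/ $\Si$ be an integral\/ $2$-cycle in $\Sp^6$ with\/ ${\bf M}(\Si)\le A$ and\/ $D(\Si)\le\de^2$, where $0<\de\le1/C$. Then there is a closed Riemann surface $S$, each of whose components has genus at most\/ $C$, and a smooth map $u:S\ra\Sp^6$ with
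\[
D(u)+|F(u)-F(\Si)|\le C\de^2.
\]
\label{genus}
\end{thm}

The idea is that at scale $\de$, away from boundedly many points, $\Si$ looks like a stack of parallel planes. Uncontrolled topology can hide only between sheets which are very close. We remove it by pressing such sheets together.

\subsection{The picture at scale $\de$}

Replace $\Si$ by the cycle of Lemma \ref{select}, and {\it magnify $\R^7$ by $1/\de$}, keeping the same notation. Then $\Si$ has mass at most $C\de^{-2}$ and mean curvature at most $6\de$, and $\int\gamma^2\d\mu\le1$. Fix an integer $Q=Q(A)$ with $\mu(B_r(x))\le Qr^2$ for all $x,r$, and put
\[
m=Q+1,\qquad r_k=10^{4k}\quad(1\le k\le m),\qquad R=10^4r_m.
\]
Define $b:\R^7\ra(0,\iy)$ by
\[
b(x)^2=\de^2+\int{\rm e}^{-|x-y|}\Bigl(\gamma_y^2+\int_{B_{2R}(y)}|T_y-T_z|^2\d\mu(z)\Bigr)\d\mu(y).
\]
The definition and Proposition \ref{tilt}, with $\rho=2R\de$, give
\begin{equation}
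b(x)\le{\rm e}^{|x-x'|}b(x')\quad\text{and}\quad\textstyle\int b^2\d\mu\le C.\label{bL2}
\end{equation}

\begin{lem} Take a sequence of such cycles, with points $y$ in their supports for which $b(y)\ra0$, and translate $y$ to $0$. Then a subsequence converges in $B_{R/2}(0)$ to a sum of at most\/ $Q$ parallel, equally oriented planes, not necessarily distinct. The mass measures and the supports also converge.
\label{model}
\end{lem}

\begin{proof} Along a subsequence $\int_{B_R}|T-P_0|^2\d\mu\ra0$ for a constant unit simple 2-vector $P_0$, and the mass measures converge to some $\mu_\iy$. So the limit in $B_R$ is the integral current $P_0\mu_\iy$. As it has no boundary, $\mu_\iy$ is invariant under translations along $P_0$. Hence the limit is a sum of parallel discs. Each one meeting $B_{R/2}$ has area greater than $R^2$, so there are at most $Q$ of these. The supports converge by the lower density bound.
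\end{proof}

Fix a small $\ep>0$, depending only on $A$. Near any point of $\spt\Si$ where $b<\ep$, the cycle is then as close as we like to such a sum of planes, which we call the {\it model}. By \eq{bL2}, the set $\mathcal B=\{y\in\spt\Si:b(y)\ge\ep\}$ is covered by $C$ unit balls. Let $\psi$ be a mollification, at scale 1, of $\min({\rm dist}(\cdot,\mathcal B),10R)$. Put
\[
U=\bigl\{x:{\rm dist}(x,\spt\Si)<R/100,\ \psi(x)>R/2\bigr\}.
\]
For $x\in U$, let $P(x)$ be the unit simple 2-vector nearest to the average of $T_y$ with respect to $\chi(10|y-x|/R)\,\d\mu(y)$. We also regard $P(x)$ as an oriented plane. From the definition of $b$ we get
\begin{equation}
\textstyle\int_{B_{R/5}(x)}|T_y-P(x)|^2\d\mu(y)\le Cb(x)^2,\qquad|\nabla^jP|\le C_jb\quad(j\ge1).\label{Pest}
\end{equation}
Moreover $P(x)$ is within $Cb(x)$ of a complex line in $T_{x/|x|}\Sp^6$.

\begin{dfn} Call a smooth function $f$ on an open subset of $U$ {\it slow} if $|\nabla^jf|\le C_j$ and $|\nabla_X\nabla^jf|\le C_jb$ at each point $x$, for all $j\ge0$ and all unit $X\in P(x)$.
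\end{dfn}

By \eq{bL2}, \eq{Pest} and the chain rule, slow functions are closed under smooth operations, and under composition with maps $\id+f$ where $f$ is slow. The function $\psi$ is slow, as $b\ge1/C$ wherever $\d\psi\ne0$.

The main examples are $f(x)=\int K(P(x),y-x)\,\d\mu(y)$, where $K(P,v)$ is smooth and supported in $|v|<R/5$. For unit $X\in P(x)$, equation \eq{Pest} gives
\[
\nabla_Xf=-\textstyle\int{\rm div}_\Si(KX)\,\d\mu+O(b).
\]
This is $O(b)$ by the mean curvature bound. The same argument applies to the derivatives of $f$, so $f$ is slow.

\subsection{Collapsing clusters of sheets}

For $x\in U$ split $y-x=v^\top+v^\perp$ along $P(x)$ and its orthogonal complement. Let $\eta$ be a radial bump function on the unit disc with integral 1. Let $\zeta\ge0$ be smooth, equal to 1 on $[1,100]$ and supported in $[\ha,200]$. For $1\le k\le m$ define slow functions
\begin{align*}
g_k(x)&=\textstyle\int\eta(v^\top)\,\zeta(|v^\perp|/r_k)\,\d\mu(y),\\
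G_k(x)&=\textstyle\int\eta(v^\top)\,\chi(|v^\perp|/10r_k)\,v^\perp\,\d\mu(y)\in P(x)^\perp.
\end{align*}
Roughly, $g_k$ counts the sheets at distance about $r_k$ from $x$, and $G_k$ points to the centre of the nearby sheets. Define the {\it centre surfaces}
\[
S_k=\bigl\{x\in U:{\rm dist}(x,\spt\Si)<2r_k,\ \psi(x)>R,\ g_k(x)<{\textstyle\frac34},\ G_k(x)=0\bigr\}.
\]

\begin{lem} If\/ $\ep$ is small enough then the following hold.
\begin{itemize}
\item[{\rm(a)}] For $x\in S_k$, the zero set of\/ $G_k$ in $B_{9r_k}(x)$ is a single disc, $C^2$-close to a plane. In this ball, $\spt\Si$ lies within $\frac32r_k$ of that plane, and comes within $\frac32r_k$ of\/ $x$.
\item[{\rm(b)}] $S_k$ is a smooth surface, with tangent planes $P+O(b)$, second fundamental form $O(b)$, and $\int_{S_k}b^2\le C$. Its open normal discs of radius $4r_k$ are disjoint. Call their union the {\rm tube} of\/ $S_k$, and let $\pi_k$ be its projection to $S_k$. Then $\pi_k-\id$ is slow.
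\item[{\rm(c)}] If\/ $y\in\spt\Si$ and $\psi(y)>2R$, then for some $k$ the ball\/ $B_{r_k}(y)$ lies in the tube of\/ $S_k$, and $g_k\circ\pi_k<\frac18$ on it.
\end{itemize}
\label{centre}
\end{lem}

\begin{proof} By Lemma \ref{model}, $g_k$ and $G_k$ are $C^3$-close to their values for the model. If $x\in S_k$ then no plane of the model has distance from $x$ in $[r_k,100r_k]$. So some number $q\ge1$ of planes lie within $r_k$ of $x$. On $B_{9r_k}(x)$, the model value of $G_k$ is $q$ times the normal vector pointing to the mean of these planes. Part (a) follows from the implicit function theorem.

As $G_k$ is slow and $\d G_k$ is uniformly invertible on $P^\perp$, the tangent plane of $S_k$ is $P+O(b)$, and is the restriction of a slow function. So the second fundamental form and all its derivatives are $O(b)$. This makes $\pi_k-\id$ slow. If two normal discs meet then their centres are less than $8r_k$ apart. They then lie on one nearly flat disc, by (a), and so coincide. The integral bound follows from (a), \eq{bL2} and the lower density bound. This proves (b).

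The $Q+1$ intervals $[r_k/10,300r_k]$ are disjoint, so one of them contains no distance from $y$ to a plane of the model. For this $k$, take the mean of the planes within $r_k/10$ of $y$. The model $g_k$ vanishes on it, and the model $G_k$ vanishes on it transversely. This gives (c).
\end{proof}

Orient $S_k$ by $P$. Define $\Phi_k:\R^7\ra\R^7$ to be the identity outside the tube of $S_k$. On the tube, writing $x=\pi_k(y)$, put
\begin{equation}
\Phi_k(y)=y+\chi\bigl(3g_k(x)\bigr)\,\chi\Bigl(\frac{|y-x|^2}{6r_k^2}\Bigr)\Bigl(1-\chi\Bigl(\frac{\psi(x)}{2R}\Bigr)\Bigr)(x-y).\label{Phi}
\end{equation}
The set $\{x\in S_k:g_k\le\frac23,\ \psi\ge2R\}$ is compact by (a), so $\Phi_k$ is smooth. It preserves each normal disc and moves points by less than $4r_k$, and $\Phi_k-\id$ is slow. Write
\[
\Phi_{jk}=\Phi_k\circ\cdots\circ\Phi_{j+1},\quad\Phi_{jj}=\id,\quad
\Si^k=(\Phi_{0k})_*\Si\quad\text{and}\quad S_0=\spt\Si.
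\]

Until the end of \S\ref{s43} we work only where $\psi>5R$. There the third cut-off in \eq{Phi} equals 1, the constants in terms $O(b)$ do not depend on $\ep$, and so these terms are small.

If $x\in S_j$ and $0\le j<k$ then $\Phi_{j,k-1}(x)$ is within $r_k/100$ of $\spt\Si$. So if it lies in the tube of $S_k$ then it is within $2r_k$ of $S_k$, by (a), and the second cut-off equals 1. Let $O_{jk}$ be the open set of $x\in S_j$ for which $\Phi_{j,k-1}(x)$ lies in the tube, over a point where $g_k<\frac13$. We have shown that $\Phi_{jk}$ maps $O_{jk}$ into $S_k$. For $j\ge1$ this map is $C^1$-close to a translation on unit balls in $S_j$. So it is an orientation-preserving local diffeomorphism, and distinct points with the same image are at least 1 apart.

Taking $j=0$, the constancy theorem shows that
\begin{equation}
\Si^k=Q_k[S_k]\quad\text{in the part of the tube over $\{g_k<\textstyle\frac13\}$,}\label{const}
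\end{equation}
where $Q_k$ is a locally constant integer. By homotopy, $Q_k$ is the degree of $\pi_k$ on $\Si$, which is the number $q$ in the proof above. Thus $1\le Q_k\le Q$.

\subsection{Cutting and regluing}
\label{s43}

For $1\le j<k\le m$, define functions on open subsets of $S_j$ by
\[
h_{jj}=g_j,\qquad h_{jk}=g_k\circ\Phi_{jk}\ \text{ on }O_{jk},\qquad h_{j,m+1}=\psi\circ\Phi_{jm}.
\]
Their gradients on $S_j$ are $O(b)$. Given $c_1,\ldots,c_m\in(\frac18,\frac14)$ and $c_{m+1}\in(6R,7R)$, call $\{h_{jk}=c_k\}$ the $k$-{\it wall}\/ in $S_j$. We can choose the $c_k$ so that, in each $S_j$:
\begin{itemize}
\item[(i)] the walls are regular level curves, meeting transversely and at most two at a time, in at most $C$ points;
\item[(ii)] the integral of $b$ along the $j$-wall is at most $C$;
\item[(iii)] the $(m+1)$-wall has length and total absolute geodesic curvature at most $C$, in the metric pulled back by $\Phi_{jm}$.
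\end{itemize}
Indeed, transversality holds for almost all $(c_k)$ by Sard's Theorem. By the area and coarea formulae, the averages over $(c_k)$ of the quantities in (i) and (ii) are at most $C\int_{S_j}b^2\le C$. Those in (iii) have average at most $\int(|\nabla h|+|\nabla^2h|)$ with $h=h_{j,m+1}$. This is bounded, as $h$ is constant outside a region of area $C$. So Chebyshev's inequality gives suitable $c_k$.

Put $W_k=\{x\in S_k:g_k(x)\le c_k\}$. Let $Y_j$ be the set of $x\in W_j$ such that $h_{jk}(x)\ge c_k$ for all $j<k\le m+1$ for which $h_{jk}(x)$ is defined. The sets $\{h_{jk}\le c_k\}$ are closed in the region we consider, since $\Phi_{j,k-1}(S_j)$ stays away from the outer boundary of the tube. So $Y_j$ is a compact surface with corners, bounded by arcs of walls.

For $j\le k$, let $Y_j^k$ be the set of $x\in W_j$ with $\Phi_{jl}(x)\notin W_l$ for all $j<l\le k$. Define $Y_0^k\subset\spt\Si$ in the same way. Then
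\begin{equation}
\Si^k=\sum_{j=1}^k(\Phi_{jk})_*\bigl(Q_j[Y_j^k]\bigr)+(\Phi_{0k})_*\bigl(\Si|_{Y_0^k}\bigr).\label{decomp}
\end{equation}
This follows by induction on $k$. The restriction of $\Si^k$ to $W_k$ is $Q_k[W_k]$ by \eq{const}, and its restriction to the complement is found by pushing forward the previous identity. By Lemma \ref{centre}(c), $Y_0^m$ is empty in our region. Hence
\begin{equation}
\Si^m|_{\{\psi>c_{m+1}\}}=\textstyle\sum_{j=1}^m(\Phi_{jm})_*\bigl(Q_j[Y_j]\bigr).\label{pieces}
\end{equation}

\begin{prop} Take $Q_j$ copies of each component of\/ $Y_j$, for all $j$. These can be glued along all their edges except those on the $(m+1)$-walls, to form a compact oriented surface $Y$ with boundary on which the $\Phi_{jm}$ define a continuous map. Each component of\/ $Y$ has Euler characteristic at least\/ $-C$.
\label{glue}
\end{prop}

\begin{proof} Fix $k\le m$, and let $\Gamma_k$ be the part of $\pd Y_k$ on the $k$-wall. Let $\tilde\Gamma_k$ be the disjoint union of the edges on $k$-walls in all the copies of the $Y_j$ with $j<k$. The maps $\Phi_{jk}$ send $\tilde\Gamma_k$ to $\Gamma_k$, by the definition of the $Y_j$. Call a point of $\Gamma_k$ a {\it vertex} if it is a corner of $Y_k$, or the image of a corner. By (i) there are at most $C$ vertices, and each has at most $C$ preimages, as these are 1-separated and lie in a ball of radius $R$. By compactness, $\tilde\Gamma_k\ra\Gamma_k$ is a finite covering away from the vertices.

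We claim that it has degree $Q_k$. Let $z\in\Gamma_k$ not be a vertex. No point of $S_k$ near $z$ is sent into $W_l$ by $\Phi_{kl}$, for any $l>k$. As $Y_0^m$ is empty, the last term of \eq{decomp} therefore vanishes near $z$. For the same reason, $Y_j^k$ agrees with the interior of $Y_j$ near the preimages of $z$. Each preimage in $\tilde\Gamma_k$ has a half-disc neighbourhood, which maps with positive orientation to the side of $\Gamma_k$ outside $W_k$. Comparing \eq{const} and \eq{decomp} on this side proves the claim.

The covering is trivial over each arc between vertices. Suppose it is nontrivial over a circle $z(s)$ of length $l$ with no vertex. Then some lift $x(s)$ in some $S_j$ has $x(l)\ne x(0)$, so that $|x(l)-x(0)|\ge1$. But $|(x-z)'|\le Cb$, as $\Phi_{jk}-\id$ is slow. So the integral of $b$ round the circle is at least $1/C$, and by (ii) there are at most $C$ such circles. Add one vertex on each.

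The covering is now trivial over each component of $\Gamma_k$ minus the vertices. Glue its $Q_k$ sheets to the $Q_k$ copies of that edge of $Y_k$, in any order. Doing this for all $k$ pairs off every edge not on an $(m+1)$-wall, compatibly with the orientations and with the maps $\Phi_{jm}$. This defines $Y$.

Give the pieces the metrics pulled back by $\Phi_{jm}$. These immersions have second fundamental form $O(b)$, so the total absolute Gauss curvature is at most $C$. The two sides of a glued edge map to opposite sides of one curve in the immersed surface $\Phi_{km}(S_k)$, so their geodesic curvatures cancel. The remaining edges contribute at most $C$, by (iii). There are at most $C$ corners in all, counting the preimages of vertices. So the Gauss--Bonnet formula bounds the Euler characteristic of each component.
\end{proof}

\subsection{Proof of Theorem \ref{genus}}

Cap each boundary circle of $Y$ with a disc, mapped to the cone on its image curve from a point of that curve. By (iii), the cones have total area at most $C$, and stay within $C$ of $\spt\Si$. Compose with the radial projection $p:x\mapsto x/|x|$. We get a Lipschitz map $u:S\ra\Sp^6$ from a closed oriented surface whose components have genus at most $C$.

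On $Y$ the tangent planes of $u$ are within $Cb$ of complex lines. As $p$ multiplies areas by at most $2\de^2$, we have
\[
{\rm Area}(u)-F(u)\le C\de^2\Bigl(1+\textstyle\sum_j\int_{S_j}b^2\Bigr)\le C\de^2.
\]
The part of $\Si^m$ where $\psi\le c_{m+1}$ has mass at most $C$. So \eq{pieces} gives $|F(u)-F(p_*\Si^m)|\le C\de^2$.

Next put $f=\Phi_{0m}-\id$, and consider the homotopy $H(s,y)=p(y+sf(y))$ for $s\in[0,1]$. On $\spt\Si$ it is constant in $s$ outside $U$. As $f$ is slow, $\id+s\,\d f$ sends $T_y$ to within $C(|T_y-P(y)|+b)$ of a complex line. Since $\d\om(v,Jv,\cdot)=0$, we find that
\[
|F(p_*\Si^m)-F(p_*\Si)|=\Bigl|\int_{[0,1]\times\Si}H^*\d\om\Bigr|
\le C\de^3\int_U\bigl(|T-P|+b\bigr)\d\mu\le C\de^2.
\]
The last step uses \eq{bL2}, \eq{Pest}, the mass bound $C\de^{-2}$ and the Cauchy--Schwarz inequality. Here $p_*\Si$ is the cycle of Lemma \ref{select} before magnification.

Finally, approximate $u$ by a smooth map in $C^0\cap W^{1,2}$. Give $S$ the conformal structure of $u^*g+\ep'g_S$, where $g$ is the round metric and $g_S$ is any metric on $S$. Then $E(u)$ is at most the area of this metric, which tends to ${\rm Area}(u)$ as $\ep'\ra0$. This proves the theorem.\hfill$\square$

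\section{Harmonic necks and integrable systems}
\label{s5}

For small $t={\rm e}^{-L+i\vartheta}\in\C$, define
\[
Z_t=\bigl\{(x,y)\in\C^2:xy=t,\ |x|,|y|\le1\bigr\},\qquad\tau(t)=(1/L,Lt)\in\R\times\C.
\]
Writing $x={\rm e}^{-s+i\theta}$ identifies $Z_t$ with the flat cylinder $[0,L]\times\Sp^1$. Let $Z_0$ be the disjoint union of the discs $|x|\le1$ and $|y|\le1$, and put $\tau(0)=0$.

We shall solve the Dirichlet problem on $Z_t$ by the method of Dorfmeister, Pedit and Wu \cite{DPW}. Traizet \cite{Trai} used this method to open nodes in constant mean curvature surfaces, and found a similar dependence on $t\log t$.

\begin{thm} Let\/ $o\in\Sp^6$. For each pair $f$ of loops in $\Sp^6$ which is $H^{5/2}$-close to the constant\/ $o$, and each small\/ $t\in\C$, there is a harmonic map $v:Z_t\ra\Sp^6$ with image near $o$ and boundary values $f$, with these properties.
\begin{itemize}
\item[{\rm(a)}] The outward normal derivative of\/ $v$ is $\mathcal N(f,\tau(t))$, where $\mathcal N(f,\tau)$ is a real analytic $H^{3/2}$-valued map defined near $(o,0)$.
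\item[{\rm(b)}] $|\d v|\le C\|f-o\|({\rm e}^{-s}+{\rm e}^{s-L}+1/L)$ for $t\ne0$, with $C$ absolute.
\item[{\rm(c)}] $v$ depends smoothly on $f$, and on $(f,t)$ for $t\ne0$. Within any fixed distance of\/ $\pd Z_t$ it depends continuously in $C^1$ on $(f,t)$, including at $t=0$.
\end{itemize}
\label{neck}
\end{thm}

\begin{proof} The map $v\mapsto I-2vv^T$ identifies a neighbourhood of $o$ homothetically with the local fixed set of two isometries of ${\rm U}(7)$, inversion and complex conjugation. Harmonic maps into a small ball are determined by their boundary values \cite{JaKa}. So it is enough to prove the theorem with target ${\rm U}(7)$.

Let $\mathcal W$ be the algebra of $H^1$ loops $\{|\la|=1\}\ra\mathfrak{gl}(7,\C)$. Let $\mathcal W_+$ and $\mathcal W'$ be the subspaces with Fourier modes $\la^n$ for $n\ge0$ and $n\le-2$ respectively, and let $[\,\cdot\,]'$ be the projection to $\mathcal W'$. Now $\mathcal W$ is the direct sum of $\mathcal W_+$ and the space of skew-Hermitian loops vanishing at $\la=1$. So each $\Psi$ near $I$ factors real analytically as $\Psi=\Psi_u\Psi_+$, with $\Psi_u$ unitary, $\Psi_u(1)=I$ and $\Psi_+\in\mathcal W_+$. Put $\Upsilon(\Psi)=\Psi_u(-1)$. For a constant matrix $a$, and $X\in\mathcal W_+$, we have
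\begin{equation}
\d\Upsilon_I(\la^{-1}a+X)=-2(a-a^*).\label{dUps}
\end{equation}

Suppose $\Psi=\Psi_u\Psi_+$ depends holomorphically on $x$, and $[\Psi^{-1}\d\Psi]'=0$. The negative Fourier part of $\Psi_u^{-1}\d\Psi_u$ is then of the form $\la^{-1}\xi\,\d x$. Hence
\[
\Psi_u^{-1}\d\Psi_u=(\la^{-1}-1)\xi\,\d x-(\la-1)\xi^*\,\d\bar x.
\]
This is Uhlenbeck's equation for an extended solution \cite{Uhle}, and implies that $\Psi_u(-1)$ is harmonic. We shall find such $\Psi$ on $Z_t$ of the form $x^Bg$.

For $r=\frac32,\frac52$, let $\mathcal H^r$ be the space of series $a_0+\sum_{n\ge1}(a_nx^n+a_{-n}y^n)$ with $a_n\in\mathcal W$ and $\sum(1+|n|)^{2r}\|a_n\|^2<\iy$. The relation $xy=t$ makes this a Banach algebra. The product is a power series in $t$ whose coefficients are uniformly bounded bilinear maps, so it is analytic in $t$ near 0. So are the restriction maps to $\pd Z_t$. On $Z_t$ the operator $x\frac{\d}{\d x}$ is $\mathcal D=x\pd_x-y\pd_y:\mathcal H^{5/2}\ra\mathcal H^{3/2}$.

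Let $a,g'\in\mathcal H^{5/2}$ have no constant terms, where $a$ has coefficients in $\mathfrak{gl}(7,\C)$ and $g'$ has coefficients in $\mathcal W'$. Let $c\in\mathfrak u(7)$ and $B'\in\mathcal W'$. Put
\[
g=I+\la^{-1}a+g',\quad
B=(\la^{-1}-\la)c+B'+(B')^*-h_0-h_1(\la+\la^{-1}),
\]
where $h_0,h_1$ are the Hermitian matrices which make $B(\pm1)=0$. Then $B$ is a Hermitian loop, real linear in $(c,B')$, with $[B]'=B'$. Consider the equation
\begin{equation}
\bigl[g^{-1}(Bg+\mathcal Dg)\bigr]'=0.\label{pot}
\end{equation}
At the origin its derivative in $(g',B')$ is $\mathcal Dg'+B'$. This is an isomorphism onto the $\mathcal W'$-valued part of $\mathcal H^{3/2}$. So \eq{pot} determines $(g',B')$ as a real analytic function of $(a,c,t)$ near 0.

When $a=0$ the solution is $(g',B')=0$. When $t=0$, taking the constant term is an algebra homomorphism, and so \eq{pot} gives $B'=0$. Therefore
\[
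B'=({\rm Re}\,t)B_1+({\rm Im}\,t)B_2,
\]
with $B_1,B_2$ analytic in $(a,c,t)$ and of size $O(\|a\|)$. Now put $c=\hat c/L$ and $\hat B=LB$. With $\tau=(\tau_1,\tau_2)=\tau(t)$ we have $c=\tau_1\hat c$, $t=\tau_1\tau_2$ and $LB'=({\rm Re}\,\tau_2)B_1+({\rm Im}\,\tau_2)B_2$. So $g$, $\hat B$ and $B=\tau_1\hat B$ extend to {\it analytic functions of}\/ $(a,\hat c,\tau)$ near 0.

For $v_0\in{\rm U}(7)$ near $o$, define
\begin{equation}
v=v_0\Upsilon({\rm e}^{-sB}g)\quad\text{on }Z_t.\label{vdef}
\end{equation}
This makes sense because $\|sB\|\le\|\hat B\|$ is small. The locally defined holomorphic map $\Psi=x^Bg$ satisfies $[\Psi^{-1}\d\Psi]'=0$, by \eq{pot}. It differs from ${\rm e}^{-sB}g$ by the left factor ${\rm e}^{i\theta B}$, which is a unitary loop equal to $I$ at $\la=\pm1$. So $v$ is harmonic. When $t=0$ we use $v_0\Upsilon(g)$ on the first disc and $v_0\Upsilon({\rm e}^{-\hat B}g)$ on the second. These are harmonic too.

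In all cases the boundary values are $v_0\Upsilon(g)$ on $|x|=1$ and $v_0\Upsilon({\rm e}^{-\hat B}g)$ on $|y|=1$. They are analytic in $(v_0,a,\hat c,\tau)$. So are the normal derivatives, because $\pd_s({\rm e}^{-sB}g)=-{\rm e}^{-sB}(Bg+\mathcal Dg)$. Write $a=a_+(x)+a_-(y)$. By \eq{dUps}, the linearization of the boundary values in $(v_0,a,\hat c)$ at $(o,0,0,0)$ is
\[
\bigl(\dot v_0-2(a_+-a_+^*),\ \dot v_0+4\hat c-2(a_--a_-^*)\bigr).
\]
This is an isomorphism onto pairs of $H^{5/2}$ loops in $\mathfrak u(7)$. So $(v_0,a,\hat c)$ is an analytic function of $(f,\tau)$, which proves (a). It equals $(o,0,0)$ when $f=o$, so $\|a\|+|\hat c|\le C\|f-o\|$. Part (b) follows from $|\d v|\le C(\|B\|+\|\mathcal Dg(x,y)\|)$, and (c) follows from \eq{vdef}.
\end{proof}

\section{The \L ojasiewicz inequality}
\label{s6}

We first treat maps of bounded genus. For earlier inequalities of this type near bubble trees, see Topping \cite{Topp}, Malchiodi, Rupflin and Sharp \cite{MRS} and Rupflin \cite{Rupf}.

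\begin{prop} Let\/ $u_i:S_i\ra\Sp^6$ be smooth maps from closed connected Riemann surfaces of bounded genus. Suppose $E(u_i)\ra E_\iy<\iy$ and\/ $D(u_i)\le\de_i^2$, where $0<\de_i\ra0$. Then $\ka_n(|E(u_i)-E_\iy|)\le C\de_i$ along a subsequence, for some $n$ and\/ $C$.
\label{maps}
\end{prop}

The proof occupies \S\ref{s61}--\S\ref{s63}, where constants may depend on the sequence.

\subsection{Passing to a nodal limit}
\label{s61}

\begin{lem} There are absolute constants $\ep_1,c,C>0$ such that if $u:[0,L]\times\Sp^1\ra\Sp^6$ has $D(u)\le\de^2\le\ep_1$, and has energy at most\/ $\ep_1$ on each segment of length $1$, then
\begin{equation}
E\bigl(u|_{[s,L-s]\times\Sp^1}\bigr)\le2\de^2+C{\rm e}^{-cs}.\label{decay}
\end{equation}
\end{lem}

\begin{proof} Let $Z$ be a subcylinder, of energy $E_Z$, and put $e=\int_{\pd Z}|u_\theta|^2$. Cap both ends by harmonic discs in $\R^7$. Then \eq{iso} gives $E_Z\le\de^2+e+C(E_Z+e)^{3/2}$. So $E_Z\le2\de^2+Ce$ whenever $E_Z$ is less than an absolute constant. Each unit segment contains a circle with $\int|u_\theta|^2\le2\ep_1$. Enlarging $Z$ from one such circle to the next, we see by induction that the total energy is at most $C\ep_1$. So the left hand side $a(s)$ of \eq{decay} satisfies $a\le2\de^2-Ca'$, and we integrate.
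\end{proof}

We use the standard description of curves near a nodal curve \cite[\S9]{FuOn}. Let $\hat S$ be its normalization. Choose disjoint coordinate discs $|x|\le1$ and $|y|\le1$ about the two preimages of each node, and let $S'$ be the complement of their interiors. Nearby curves $S(\sigma,t)$ are made by replacing the $a^{\rm th}$ pair of discs by $Z_{t_a}$, and varying the complex structure in the interior of $S'$. For the latter we use Beltrami differentials which are linear in a finite-dimensional parameter $\sigma$.

\begin{lem} After passing to a subsequence, and modifying $(S_i,u_i)$ so that\/ $E$ and\/ $D$ change by $O(\de_i^2)$, we may assume the following.
\begin{itemize}
\item[{\rm(a)}] $S_i=S(\sigma_i,t_i)$ for a fixed, possibly disconnected nodal curve, where $(\sigma_i,t_i)\ra0$ and all components of\/ $t_i$ are nonzero.
\item[{\rm(b)}] Each neck satisfies \eq{decay} with $\de=\de_i$, and has length $L\le\de_i^{-1/2}$.
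\item[{\rm(c)}] Away from the nodes, $u_i$ converges in $H^1_{\rm loc}$ to a smooth $J$-holomorphic map $u_\iy:\hat S\ra\Sp^6$. This takes the same value at the two preimages of each node.
\end{itemize}
\label{limit}
\end{lem}

\begin{proof} Add marked points to $S_i$ and take Deligne--Mumford limits, as in the proof of Gromov compactness \cite[\S11]{FuOn}. This procedure uses only the energy measures. If energy at least $\ep_1$ concentrates at a smooth point, we create a sphere at the scale of the smallest nearby disc of energy $\ep_1/2$. This sphere keeps energy $\ep_1/2$ at all later stages. If a unit segment of energy at least $\ep_1$ moves away from both ends of a neck, we mark a point in it. The new component either keeps this energy or has a concentration point. So the procedure stops. We obtain (a), with no concentration of size $\ep_1$, and with \eq{decay} on the necks after shrinking the discs.

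A weak limit $u_\iy$ satisfies $u_y=u\times u_x$, and so $\Delta u=-2u_x\times u_y=-|\d u|^2u$. It has finite energy, so this holds weakly on all of $\hat S$, and $u_\iy$ is smooth by Wente's theorem \cite{Went}.

Put $w=u_i-u_\iy$, and let $\mathfrak m$ be the limit of the energy measures of $w$, away from the nodes. Since $D(u_i)\ra0$, we have $w_y-u_i\times w_x\ra0$ in $L^2_{\rm loc}$. Also $\vp(u_\iy,w_x,w_y)\ra0$ as distributions, by the weak continuity of Jacobians. So for a cut-off function $\eta\ge0$, equation \eq{iso} gives
\[
\textstyle\int\eta^3\d\mathfrak m=\lim F(\eta w)\le C\bigl(\int\eta^2\d\mathfrak m\bigr)^{3/2}.
\]
Small discs have $\mathfrak m$-measure at most $\ep_1$, so $\mathfrak m=0$ if $\ep_1$ is small. Thus the convergence is strong.

Suppose a neck has $L>\de_i^{-1/2}$ along a subsequence. By \eq{decay} there is a circle near its middle with $\int|u_\theta|^2\le C\de_i^2$. Cut there, and fill in both sides by discs in $\Sp^6$ of energy $O(\de_i^2)$. This removes the node, and by \eq{decay} the convergence is now strong near its preimages. The remaining necks satisfy (b). On these, \eq{decay} shows that the means of $u_i$ on the circles at $s$ and $L-s$ differ by at most $C(\de_iL+{\rm e}^{-cs/2})$. Letting $i\ra\iy$ and then $s\ra\iy$ completes (c).
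\end{proof}

\subsection{Reduction to finitely many variables}
\label{s62}

Let $\eta>0$ be a small absolute constant, to be chosen in \S\ref{s63}. Shrink the discs, so that the boundary values of $u_\iy$ on each pair are very close to a constant. Fix a metric on $S'$. Let $\Pi$ be the $L^2(S',\R^7)$ projection onto the span $\mathcal V$ of the first few Neumann eigenspaces. For $w:S(\sigma,t)\ra\R^7$ put $\|w\|^2=\|\d w\|_{L^2}^2+|\Pi w|^2$.

Consider maps $v$ on $S(\sigma,t)$ which are $H^3$-close to $u_\iy$ on $S'$, and are given on the necks by Theorem \ref{neck}. If the discs are small enough and $\mathcal V$ is large enough, then
\begin{equation}
\nu(w)^2:=\textstyle\int|\d v|^2|w|^2\le\eta\|\d w\|_{L^2}^2+C_1|\Pi w|^2,\label{hardy}
\end{equation}
with $C_1$ independent of $v,\sigma,t$. To see this, note that on a neck
\[
\textstyle\int|w(s,\theta)|^2\d\theta\le2\int_{\pd S'}|w|^2+2\min(s,L-s)\|\d w\|_{L^2}^2.
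\]
So by Theorem \ref{neck}(b), the necks contribute at most a small multiple of $\|\d w\|_{L^2}^2+\int_{\pd S'}|w|^2$. Then use the compactness of $H^1(S')\ra L^2(S')\oplus L^2(\pd S')$ to choose $\mathcal V$. The same estimate holds for $v=u_\iy$ on $\hat S$.

Fix $\Lambda$ much larger than $C_1$. For $p\in\mathcal V$ near $\Pi u_\iy$, we seek a critical point $v:S(\sigma,t)\ra\Sp^6$ of
\begin{equation}
E(v)+\ha\Lambda|\Pi v-p|^2.\label{pen}
\end{equation}
On the necks we take $v$ from Theorem \ref{neck}. What remains is the Euler--Lagrange equation on $S'$, with the boundary condition $\pd_nv+\mathcal N(v|_{\pd S'},\tau)=0$. Here $\tau=(\tau(t_a))$, but we now let $\tau$ vary freely near 0. Project both equations to $u_\iy^*T\Sp^6$. They are then analytic in $(v,p,\sigma,\tau)$, for $v\in H^3(S',\Sp^6)$, with values in $H^1(S')\times H^{3/2}(\pd S')$.

One solution is $(u_\iy,\Pi u_\iy,0,0)$. The linearization in $v$ there is the elliptic transmission problem across $\pd S'$ belonging to the quadratic form
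\[
\textstyle\int_{\hat S}\bigl(|\d w|^2-|\d u_\iy|^2|w|^2\bigr)+\Lambda|\Pi w|^2
\]
on sections of $u_\iy^*T\Sp^6$. This form is coercive by \eq{hardy}. So the linearization is invertible, by the Lax--Milgram theorem and elliptic regularity. We obtain a solution with $v|_{S'}$ analytic in $(p,\sigma,\tau)$.

For $t_a={\rm e}^{-L_a+i\vartheta_a}$ introduce the coordinate $q_a={\rm e}^{i\vartheta_a}/L_a$. Let $\mathcal E(p,\sigma,q)$ be the value of \eq{pen} at the solution. It is a smooth function on the product of a small box and some small punctured discs. As $v$ is a critical point, we find $\nabla\mathcal E$ by varying only $p$ and the complex structure. Thus:
\begin{itemize}
\item $\pd_p\mathcal E=\Lambda(p-\Pi v)$;
\item $\pd_\sigma\mathcal E$ is the integral over $S'$ of the Hopf differential of $v$ against a Beltrami differential;
\item $\pd_{L_a}\mathcal E$ and $\pd_{\vartheta_a}\mathcal E$ are constant multiples of the real and imaginary parts of
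\[
h_a=\textstyle\int_{\Sp^1}\bigl(|v_s|^2-|v_\theta|^2-2i\,v_s\cdot v_\theta\bigr)\d\theta.
\]
This is independent of $s$, as $v$ is harmonic on the neck.
\end{itemize}
Evaluating $h_a$ at $s=0$, we see that all of these are analytic in $(p,\sigma,\tau)$. Also $\tau(t_a)=(|q_a|,q_a|q_a|^{-2}{\rm e}^{-1/|q_a|})$. So, after shrinking the domain, $\nabla\mathcal E$ is definable in $\R_{\rm an,exp}$. Proposition \ref{KL} now gives $n$ such that
\begin{equation}
\ka_n(|\mathcal E-E_\iy|)\le|\nabla\mathcal E|\quad\text{when $\mathcal E$ is close to $E_\iy$.}\label{fin}
\end{equation}

\subsection{Proof of Proposition \ref{maps}}
\label{s63}

Drop the index $i$. Let $v$ be the solution above with parameters $(\Pi u,\sigma_i,t_i)$, and put $w=u-v$. Both $u$ and $v$ converge to $u_\iy$ away from the nodes. Both have small energy deep in the necks, by \eq{decay} and Theorem \ref{neck}(b). Hence $\|w\|\ra0$.

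We compare energies as in Colding and Minicozzi \cite{CoMi}. Since $|u|=|v|=1$, we have $v\cdot w=-\ha|w|^2$. Testing the equation for $v$ against $w-(v\cdot w)v$ gives
\[
\textstyle\int\d v\cdot\d w=-\ha\nu^2+\Lambda\int_{S'}\Pi w\cdot\bigl(w+\ha|w|^2v\bigr),
\]
where $\nu=\nu(w)$. Therefore
\begin{equation}
E(u)-E(v)=\ha\|\d w\|_{L^2}^2-\ha\nu^2+\Lambda|\Pi w|^2+O(\|w\|^3).\label{Ediff}
\end{equation}
Next, $F$ is a cubic form, and integration by parts gives
\[
F(u)-F(v)=\textstyle3\int\vp(w,v_x,v_y)+\frac32\int\bigl(\vp(w,w_x,v_y)+\vp(w,v_x,w_y)\bigr)+F(w).
\]
Here $v_x\times v_y=|v_x|^2v+v_x\times(v_y-v\times v_x)$. So the first term is at most $C\nu(\nu+D(v)^{1/2})$ and the second is at most $C\nu\|\d w\|_{L^2}$, with absolute constants. Using \eq{iso} for the third, we get
\[
|F(u)-F(v)|\le{\textstyle\frac14}\|\d w\|_{L^2}^2+\ha D(v)+C_0\nu^2+C\|w\|^3,
\]
with $C_0$ absolute. Subtracting this from \eq{Ediff} yields
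\[
D(u)\ge\ha D(v)+{\textstyle\frac14}\|\d w\|_{L^2}^2+\Lambda|\Pi w|^2-(C_0+1)\nu^2-C\|w\|^3.
\]
Take $\eta=1/(8C_0+8)$ and $\Lambda\ge(C_0+1)C_1+1$ in \S\ref{s62}. Then \eq{hardy} and $\|w\|\ra0$ give
\[
D(v)+\|w\|^2\le C\de^2,\quad\text{and so}\quad|E(u)-\mathcal E|\le C\de^2.
\]

It remains to bound $\nabla\mathcal E$. We have $|\pd_p\mathcal E|=\Lambda|\Pi w|\le C\de$. The Hopf differential is at most $C|\d v|\,|v_y-v\times v_x|$, so $|\pd_\sigma\mathcal E|\le C\de$. On the middle unit segment of a neck, Lemma \ref{limit}(b) gives
\[
\|\d v\|_{L^2}\le\|\d u\|_{L^2}+\|w\|\le C(\de+{\rm e}^{-cL/4})\le CL^{-2}.
\]
Averaging $h_a$ over this segment, we get $|h_a|\le C\de L_a^{-2}$. Hence $|\pd_{q_a}\mathcal E|\le CL_a^2|h_a|\le C\de$. So $|\nabla\mathcal E|\le C\de$, and \eq{fin} gives
\[
\ka_n(|E(u)-E_\iy|)\le\ka_n(|\mathcal E-E_\iy|)+\ka_n(C\de^2)\le C\de.
\]
This proves the proposition.\hfill$\square$

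\subsection{The inequality for cycles}

Combining this with \S\ref{s4}, we can remove all restrictions on the topology.

\begin{thm} For each $F_0\in\R$ there exist\/ $n$ and $\ep>0$ such that every integral\/ $2$-cycle $\Si$ in $\Sp^6$ with $|F(\Si)-F_0|<\ep$ satisfies
\[
\ka_n\bigl(|F(\Si)-F_0|\bigr)\le D(\Si)^{1/2}.
\]
\label{loj}
\end{thm}

\begin{proof} Suppose not. Then there are cycles $\Si_i$, with $h_i=|F(\Si_i)-F_0|$ as small as we please, such that $D(\Si_i)^{1/2}<\de_i:=\ka_i(h_i)$. In particular $h_i>0$. We may arrange that $\de_i\ra0$, and that $\de_i\le\ka_n(h_i)/i$ for all $n<i$. The masses are bounded, so Theorem \ref{genus} gives maps $u_i$ with $D(u_i)+|E(u_i)-F(\Si_i)|\le C\de_i^2$.

By \eq{iso}, a component whose energy is below an absolute constant has $E\le2D$. So we may discard all such components, at a total cost of $O(\de_i^2)$. Passing to a subsequence, a fixed number of components remain, and their energies converge to limits with sum $F_0$. Apply Proposition \ref{maps} to each. By subadditivity we get $\ka_n(h_i)\le C\de_i$ along a subsequence, for a fixed $n$. This is a contradiction when $i>\max(n,C)$.
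\end{proof}

Taking $D(\Si)=0$, we see that the numbers $F(\Si)=4\pi\Theta$ of links of associative cones cannot accumulate at any $F_0$. This gives:

\begin{cor} For each $A>0$, only finitely many numbers in $[0,A]$ are densities of associative cones in $\R^7$, or of SL cones in $\C^3$. Hence the density of an associative or SL\/ $3$-current takes only finitely many values on any compact set.
\label{discrete}
\end{cor}

\section{Uniqueness of tangent cones}
\label{s7}

We can now prove our main theorem.

\begin{thm} Let\/ $N$ be an associative current in a $7$-manifold with a $G_2$-structure, or an SL current in a $6$-manifold with an ${\rm SU}(3)$-structure. Then $N$ has a unique tangent cone at every point. If\/ $N$ is an associative current in $\R^7$ or an SL current in $\C^3$, and its mass in $B_r(0)$ is $O(r^3)$, then $r^{-1}N$ also converges to a cone as $r\ra\iy$.
\label{main}
\end{thm}

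\begin{proof} We may assume $N$ is associative. Choose coordinates centred at the point, in which the $G_2$-structure is $\vp+O(|x|)$, and use the Euclidean metric. The unit tangent 3-vector $\xi$ of $N$ at $x$ is then within $O(|x|)$ of a $\vp$-associative one. Write $p(x)=x/|x|$, and split this unit vector as $p^\top+p^\perp$ along $\xi$. Associative planes are closed under the cross product, so with $r=|x|$ we have
\begin{equation}
\vp(\xi)=1+O(r),\qquad(\d r\w\iota_p\vp)(\xi)=|p^\top|^2+O(r).\label{assoc}
\end{equation}
Let $M(r)$ be the mass of $N$ in $B_r$. Stokes' Theorem and $\d(\iota_x\vp)=3\vp$ give $3M\le(1+Cr)rM'$. Hence $M(r)\le Cr^3$.

For almost every $r$, the slice of $N$ by $\pd B_r$ rescales to an integral 2-cycle $\Si_r$ in $\Sp^6$. The number $F(\Si_r)=3r^{-3}\int_{N\cap B_r}\vp$ is bounded. Now $p^*\d\om=3r^{-3}(\vp-\d r\w\iota_p\vp)$. So by \eq{assoc} and Stokes' Theorem, $F(\Si_r)$ has a limit $F_0$ as $r\ra0$, and
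\begin{equation}
F(\Si_r)=F_0+h(r)+O(r),\quad\text{where}\quad h(r)=3\int_{B_r}\frac{|p^\perp|^2}{|x|^3}\,\d\|N\|<\iy.\label{mono}
\end{equation}
Let $A_j$ be the shell ${\rm e}^{-j-1}\le|x|<{\rm e}^{-j}$. The coarea formula and \eq{assoc} give
\[
\int_{{\rm e}^{-j-1}}^{{\rm e}^{-j}}D(\Si_r)\frac{\d r}r
=\int_{A_j}\frac{|p^\top|-|p^\top|^2+O(|x|)}{|x|^3}\,\d\|N\|,
\]
and $|p^\top|-|p^\top|^2\le|p^\perp|^2$.

Put $H_j=h({\rm e}^{-j})+C'{\rm e}^{-j}$, with $C'$ large, and $\de_j=(H_j-H_{j+1})^{1/2}$. Then there is $r\in({\rm e}^{-j-1},{\rm e}^{-j})$ with $D(\Si_r)\le\de_j^2$. By \eq{mono} it satisfies $|F(\Si_r)-F_0-H_j|\le C\de_j^2$. So Theorem \ref{loj} gives $\ka_n(H_j)\le\de_j+\ka_n(C\de_j^2)\le2\de_j$ for large $j$. Therefore
\[
\de_j=\frac{H_j-H_{j+1}}{\de_j}\le2\int_{H_{j+1}}^{H_j}\frac{\d h}{\ka_n(h)}
=\frac2{\ell_n(H_j)}-\frac2{\ell_n(H_{j+1})},
\]
and $\sum_j\de_j<\iy$. The Cauchy--Schwarz inequality on each $A_j$ now shows that
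\begin{equation}
\int_{B_r}\frac{|p^\perp|}{|x|^3}\,\d\|N\|<\iy\quad\text{for small $r$.}\label{length}
\end{equation}

Let $\alpha$ be a smooth 3-form supported in $B_\rho$. As $N$ has no boundary, Cartan's formula gives
\[
\Bigl|\frac{\d}{\d r}(r^{-1}N)(\alpha)\Bigr|=r^{-1}\bigl|(r^{-1}N)(\iota_x\d\alpha)\bigr|
\le Cr^{-5}\int_{B_{\rho r}}|x|\,|p^\perp|\,\d\|N\|.
\]
By \eq{length} and Fubini's Theorem, this is integrable at $r=0$. So $r^{-1}N$ converges as $r\ra0$, and the tangent cone is unique.

At infinity there are no error terms in \eq{assoc}. We have $F(\Si_r)=F_0-h(r)$, where $F_0$ is now the limit as $r\ra\iy$, and $h(r)$ is the integral in \eq{mono} taken over $|x|\ge r$. Use $H_j=h({\rm e}^j)+{\rm e}^{-j}$ and the shells ${\rm e}^j\le|x|<{\rm e}^{j+1}$. The same argument proves \eq{length} for the region $|x|\ge1$, so the last display is integrable at $r=\iy$.
\end{proof}

We add two remarks.
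\begin{itemize}
\item[(a)] The $G_2$- or ${\rm SU}(3)$-structure need not be closed, torsion-free or real analytic. In particular, the theorem covers almost Calabi--Yau 3-folds, after a conformal change of metric.
\item[(b)] As $\de_j\ge\ha H_j$, we have $H_j\le C/j$. So the integral in \eq{length} is $O(1/\ell_{n+1}(r))$. This gives a rate of convergence, in which $n$ depends only on the density of the cone.
\end{itemize}

\subsection{Conclusion: an open problem}

Theorem \ref{main} attaches a definite SL cone to every singular point of every SL 3-fold. Is the same true for SL $m$-folds when $m\ge4$? Both halves of our argument use the fact that the link is a surface, in \S\ref{s3} because it is pseudoholomorphic, and in \S\ref{s5} because its equations are integrable. Joyce \cite[\S7.2]{Joyc} asks whether the SL equations have an integrable structure in higher dimensions. If they do, this problem would be a natural test of it.

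\end{document}
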